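\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Entire graphs of zero scalar curvature]{Rigidity for entire graphs of zero scalar curvature in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth entire graph of dimension three or four with zero scalar curvature is a cylinder over a plane curve. No growth, convexity, or ellipticity is assumed. In dimension three this confirms the graph case of a conjecture of Alencar, do Carmo, and Elbert, which was known under a pinching condition.
\end{abstract}
\maketitle

\section{Introduction}

This paper settles, for $n=3$ and $n=4$, the Bernstein problem for the zero scalar curvature equation
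\begin{equation}
\sigma_2(\lambda)=\sum_{1\le i<j\le n}\lambda_i\lambda_j=0, \label{eq}
\end{equation}
where $\lambda_1,\dots,\lambda_n$ are the principal curvatures of a hypersurface in $\mathbb R^{n+1}$.

\begin{theorem}\label{T1}
Let $n=3$ or $4$, and let $u$ be a smooth function on $\mathbb R^n$ whose graph has zero scalar curvature. Then the graph is a cylinder over a plane curve. That is, $u$ is the sum of a linear function and a function of one linear coordinate.
\end{theorem}

The model is Bernstein's theorem for $\sigma_1(\lambda)=0$. Chern [C] showed that the scalar curvature of an entire graph cannot be a positive constant, which leads to (\ref{eq}). Solutions of (\ref{eq}) are the critical points of the total mean curvature $\int H$, where $H=\sigma_1$ [R]. Alencar, do Carmo, and Elbert [ACE] conjectured that $\mathbb R^4$ contains no complete stable solution whose Gauss--Kronecker curvature $\sigma_3$ is nowhere zero, and they proved this assuming finite total curvature. Other integral conditions were considered in [CE] and [ASZ]. Silva Neto [SN] excluded entire graphs in $\mathbb R^4$ under the pinching $-\sigma_3\ge cH^3>0$. For asymptotically flat graphs, rigidity is tied to the positive mass theorem; see Huang--Wu [HW]. We know of no earlier result for unrestricted entire graphs in a dimension $n\ge3$.

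The argument also applies to stable immersions. Stability is defined in (\ref{stab}) below.

\begin{theorem}\label{T2}
Let $n=3$ or $4$, and let $\Sigma^n\to\mathbb R^{n+1}$ be a smooth, complete, connected, two-sided, stable solution of (\ref{eq}) with $H\ge0$. Suppose that $\int_{B_R}H=O(R^3)$ as $R\to\infty$ for the geodesic balls about some point. Then $\Sigma$ is a cylinder over a plane curve.
\end{theorem}

In particular, the conjecture of [ACE] holds when the total mean curvature has at most cubic growth. One ingredient of the proof gives, by itself, a Bernstein theorem in every dimension. Write $\overline\Gamma_k=\{\lambda:\sigma_1(\lambda),\dots,\sigma_k(\lambda)\ge0\}$.

\begin{theorem}\label{T3}
Let $n\ge3$, and let $u$ be a smooth function on $\mathbb R^n$ whose graph satisfies $\lambda\in\overline\Gamma_{n-1}$ and $\sigma_{n-1}(\lambda)=0$. Then $u$ is the sum of a linear function and a convex function of $n-2$ linear coordinates.
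\end{theorem}

Much more is known when the right hand side is positive. Shankar and Yuan [SY1] proved that semiconvex entire solutions of $\sigma_2(D^2u)=1$ are quadratic. Rigidity for other Hessian equations followed in [ZZ] and [QYZZ], and interior estimates for the sigma-2 Hessian and curvature equations are now available in all dimensions [LW], [QY]. With zero right hand side there is no interior curvature estimate, because every cylinder over a curve is a solution. Ellipticity also fails wherever at most one principal curvature is nonzero.

In [SY1], a Jacobi inequality for a corrected trace is verified by projecting the third derivatives onto the tangent space of the equation. The correction in [SY1] is an additive constant. We use the same projection for the term $\ln H$ in
\[
b=\frac1{16}\ln\left(HV^5\right),\qquad V=-3\sigma_3 .
\]
The factor $V$ is suggested by the Legendre transform, the other tool of [SY1]. In three dimensions, that transform takes nondegenerate solutions of $\sigma_2(D^2u)=0$ to harmonic functions $w$, for which $\ln|\det D^2w|$ is superharmonic by Gleason--Wolff [GW]. In four dimensions, we show that $b$ satisfies a Jacobi inequality with the weight $K=\sqrt{V/H}$ (Proposition \ref{PJ}). This weight vanishes on cylinders, so it can be estimated even though $H$ cannot.

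The concentration argument of [SY1] needs uniform ellipticity, which we lack. Instead we combine the Jacobi inequality with stability, following the scheme of Schoen--Simon--Yau [SSY] for minimal hypersurfaces, and obtain
\[
\int HK^3\zeta^3\le C\int H|\nabla\zeta|^3
\]
(Proposition \ref{PI}). On a graph, each region where $H$ has a fixed sign carries total mean curvature $O(R^{n-1})$ in a ball of radius $R$ (Propositions \ref{PG} and \ref{PS}). For $n\le4$, a logarithmic cutoff then forces $K=0$.

We do not decide whether Theorem \ref{T1} holds for $n\ge5$, nor whether the growth condition in Theorem \ref{T2} can be dropped. Complete stable nonflat solutions do exist in high dimensions [SS].

\section{Weighted Jacobi inequality and growth of total curvatures}

Let $\nu$ be the unit normal and $A=-\nabla\nu$ the shape operator. The Newton tensors $T_{-1}=0$, $T_0=I$, $T_j=\sigma_jI-AT_{j-1}$ are divergence free [R], and
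\begin{gather*}
\tr T_j=(n-j)\sigma_j,\qquad \tr(T_jA)=(j+1)\sigma_{j+1},\\
\tr(T_jA^2)=\sigma_1\sigma_{j+1}-(j+2)\sigma_{j+2}.
\end{gather*}
If $\lambda\in\overline\Gamma_k$, then $T_j\ge0$ for $j\le k-1$.

Equation (\ref{eq}) says $H^2=|A|^2$. Where $H>0$, the tensor $F=T_1=HI-A$ satisfies $0\le F\le2HI$. We use the Cheng--Yau operator [CY] and its gradient form,
\[
\Delta_Fg=\dv(F\nabla g),\qquad \langle X,Y\rangle_F=\langle FX,Y\rangle,\qquad |\nabla_Fg|^2=\langle\nabla g,\nabla g\rangle_F .
\]
Set
\begin{equation}
V=\tr(FA^2)=H^3-\tr A^3=-3\sigma_3,\qquad K=\sqrt{V/H}\le\sqrt2\,H. \label{VK}
\end{equation}
Since $H=|A|$, we have $V\ge0$, with equality exactly where $A$ has rank one. Where $V>0$, the tensor $F$ is positive definite.

\subsection{Weighted Jacobi inequality}

\begin{proposition}\label{PJ}
There is a universal $\varepsilon>0$ with the following property. Let $\Sigma^n$ be a smooth solution of (\ref{eq}) with $n=3$ or $4$. Where $H>0$ and $V>0$, the function $b=\frac1{16}\ln(HV^5)$ satisfies
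\begin{equation}
\frac1K\dv(KF\nabla b)+V\ge\frac14|\nabla_F\ln K|^2+\varepsilon\left(|\nabla_F\ln V|^2+|\nabla_F\ln H|^2\right). \label{Jac}
\end{equation}
On the same set,
\begin{equation}
\Delta_F\ln V+3V\ge-\frac13|\nabla_F\ln V|^2. \label{Jac2}
\end{equation}
\end{proposition}

\begin{proof}
The case $n=3$ follows from the case $n=4$ applied to $\Sigma\times\mathbb R$. So let $n=4$, and write $\varphi=-\sigma_3=V/3$.

\smallskip
\textit{Step 1. Differentiation of $H$ and $\varphi$}

Differentiating (\ref{eq}) once and twice gives
\begin{equation}
\tr(A\nabla_kA)=HH_k,\qquad \tr(F\nabla_k\nabla_lA)=M_{kl}:=\langle\nabla_kA,\nabla_lA\rangle-H_kH_l. \label{diff}
\end{equation}
By the Gauss and Codazzi equations, and since $\tr(FA)=0$,
\[
\Delta_FA=M+\tr(FA)A^2-\tr(FA^2)A=M-VA.
\]
Taking the trace,
\begin{equation}
\Delta_FH+VH=|\nabla A|^2-|\nabla H|^2. \label{LH}
\end{equation}

Diagonalize $A$ at a point and put $F_i=H-\lambda_i$. As a function of $A$, $\varphi$ has gradient $-T_2=AF$. By the formula $6\sigma_3=H^3-3H|A|^2+2\tr A^3$ and (\ref{diff}), its second derivative in the direction $\nabla_kA$ is
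\[
HH_k^2+H|\nabla_kA|^2-2\tr\left(A(\nabla_kA)^2\right)=2\tr\left(F(\nabla_kA)^2\right)-HM_{kk}.
\]
The chain rule now gives
\begin{align}
\Delta_F\varphi+3V\varphi&=\sum_kF_k\left[2\tr\left(F(\nabla_kA)^2\right)-F_kM_{kk}\right]\nonumber\\
&=\sum_{i,j,k}F_k(F_i+F_j-F_k)A_{ijk}^2+\sum_kF_k^2H_k^2, \label{Lphi}
\end{align}
where $A_{ijk}=\nabla_kA_{ij}$ is totally symmetric. If $\{i,j,k,l\}=\{1,2,3,4\}$, the total coefficient of $A_{ijk}^2$ in (\ref{Lphi}) is
\[
2\left[(F_i+F_j+F_k)^2-2(F_i^2+F_j^2+F_k^2)\right]=6\lambda_l^2\ge0.
\]
We discard the terms with three distinct indices from (\ref{LH}) and (\ref{Lphi}).

For fixed $k$, put $t_i=A_{iik}$, $v_k=\nabla_k\ln V$, $h_k=\nabla_k\ln H$, and
\[
q_k=\sum_{i\ne k}(4F_i-F_k)t_i^2+F_k(t_k^2+H_k^2),\qquad p_k=3|t|^2-2t_k^2-H_k^2 .
\]
The remaining terms give
\begin{equation}
\begin{aligned}
\Delta_F\ln V+3V&\ge\sum_kF_k\left(\frac{q_k}\varphi-v_k^2\right),\\
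\Delta_F\ln H+V&\ge\sum_kF_k\left(\frac{p_k}{HF_k}-h_k^2\right).
\end{aligned} \label{logs}
\end{equation}
Since $16\nabla_kb=5v_k+h_k$ and $2\nabla_k\ln K=v_k-h_k$, it follows that
\[
16\left[\frac1K\dv(KF\nabla b)+V-\frac14|\nabla_F\ln K|^2\right]\ge\sum_kF_kE_k,
\]
where
\[
E_k=\frac{5q_k}\varphi+\frac{p_k}{HF_k}-\frac72v_k^2-\frac52h_k^2 .
\]
It therefore suffices to prove that, for a universal $c>0$,
\begin{equation}
E_k\ge c\,(v_k^2+h_k^2)\qquad\text{and}\qquad q_k/\varphi\ge\tfrac23v_k^2. \label{goal}
\end{equation}
These are algebraic statements about $(\lambda,t)$, where $t$ is tangent at $\lambda$ to the cone $\{\sigma_2=0\}$. They are unchanged when $\lambda$ and $t$ are multiplied by the same positive number. We take $k=4$, drop this subscript from $E,q,p,v,h$, and normalize $F_4=1$.

\smallskip
\textit{Step 2. A formula for $q$}

In Steps 2--4, sums over $i$ run from $1$ to $3$. Let $s_1,s_2,s_3$ be the elementary symmetric functions of $\lambda_1,\lambda_2,\lambda_3$, and let $\rho\in\mathbb R^3$ have components $\rho_i=\lambda_i-\lambda_i^2/s_1$. On the cone,
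\[
\lambda_4=-\frac{s_2}{s_1}=-\frac12\sum\rho_i,\qquad \varphi=\frac{s_2^2}{s_1}-s_3=\frac{s_1}2|\rho|^2 .
\]
At our point, $s_1=F_4=1$ and $H=1-s_2\ge2/3$. The derivatives of $s_1$ and $\rho_i$ along $t$ are
\[
T=\sum t_i,\qquad Y_i=(1-2\lambda_i)t_i+\lambda_i^2T .
\]
Hence
\begin{equation}
t_4=-\frac12\sum Y_i,\qquad H_4=T+t_4,\qquad v=T+\frac{2\langle\rho,Y\rangle}{|\rho|^2}. \label{first}
\end{equation}
We claim that
\begin{equation}
q=|\rho|^2T^2+2T\langle\rho,Y\rangle+3|Y|^2-\frac12\Big(\sum Y_i\Big)^2. \label{qid}
\end{equation}

To see this, write $t_i=T\lambda_i+r_i$, so that $\sum r_i=0$, and put
\[
w_i=1-2\lambda_i,\qquad y_i=w_ir_i,\qquad \xi=\sum\lambda_ir_i=-\frac12\sum y_i .
\]
Then $Y=T\rho+y$, $t_4=\xi-s_2T$, and $H_4=\xi+HT$. The coefficients $c_i=4F_i-1=3-4s_2-4\lambda_i$ satisfy
\begin{align*}
\sum c_i\lambda_i^2&=6|\rho|^2-3s_2^2-H^2,\\
\sum c_i\lambda_ir_i&=4\langle\rho,y\rangle+(4s_2-1)\xi,\\
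\sum c_ir_i^2&=3|y|^2-4\xi^2 .
\end{align*}
The first two identities follow from $\lambda_i^3=\lambda_i^2-s_2\lambda_i+s_3$. For the third, use
\[
c_i=2w_i^2+w_i(w_j+w_l)-w_jw_l,\qquad r_i^2+r_j^2-r_l^2=-2r_ir_j
\]
for $\{i,j,l\}=\{1,2,3\}$. Substituting in $q=\sum c_it_i^2+t_4^2+H_4^2$, we find
\[
q=6|\rho|^2T^2+8T\langle\rho,y\rangle+3|y|^2-2t_4^2,
\]
which is (\ref{qid}).

Introduce the scalars
\[
Z=\frac{\langle\rho,Y\rangle}{|\rho|^2},\quad N=\frac{|Y-Z\rho|}{|\rho|},\quad S=\frac{\sum Y_i}{|\rho|},\quad a=\frac{\sum\rho_i}{|\rho|},\quad \delta=3-a^2 .
\]
Splitting $(1,1,1)$ into parts parallel and perpendicular to $\rho$, we get $0\le\delta\le3$ and
\begin{equation}
|S-aZ|\le\sqrt\delta\,N,\qquad P:=3Z^2+6N^2-S^2\ge3N^2. \label{SN}
\end{equation}
Formulas (\ref{first}) and (\ref{qid}) become
\begin{equation}
v=T+2Z,\qquad \frac q\varphi=2T^2+4TZ+3Z^2+P=\frac23v^2+\frac13(2T+Z)^2+P. \label{qP}
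\end{equation}
This proves the second inequality in (\ref{goal}).

For later use, put $\omega=\delta/(6-\delta)$. When $\delta>0$, we insert $N^2\ge(S-aZ)^2/\delta$ in $P$ and complete the square:
\begin{equation}
P\ge3\omega Z^2+\frac1\omega\big(S-(1+\omega)aZ\big)^2. \label{Plow}
\end{equation}
When $\delta=0$ we have $S=aZ$, and the last term is read as zero.

\smallskip
\textit{Step 3. Tangential projection for $p$}

This step follows the treatment of the trace in [SY1]; compare also the four dimensional trace inequality of [SY2]. Put
\[
J=3-\frac2H=\frac{1-3s_2}{1-s_2}\in[0,3),\qquad d=h-T .
\]
By (\ref{diff}), the vector $\tau=t-h\lambda\in\mathbb R^4$ is perpendicular to $\lambda$ and to $(1,1,1,1)$. Its last component is $d$. The projection of $(0,0,0,1)$ onto the orthogonal complement of those two vectors has squared length
\[
1-\frac14-\frac{(\lambda_4-H/4)^2}{3H^2/4}=\frac{2J}{3H}.
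\]
Thus $d^2\le2J|\tau|^2/(3H)$. If $J=0$, then $d=0$, and we read $d^2/J$ as zero. Since $|t|^2=H^2h^2+|\tau|^2$ and $t_4=Hh-T$,
\[
\frac pH=4hT-\frac2HT^2+\frac3H|\tau|^2\ge(1+J)T^2+4Td+\frac9{2J}d^2 .
\]
Together with (\ref{qP}), this gives
\begin{equation}
E\ge Q:=(5+J)T^2+6TZ+Z^2-Td+\Big(\frac9{2J}-\frac52\Big)d^2+5P. \label{Q}
\end{equation}
By (\ref{first}), the variables are linked by
\begin{equation}
d=\gamma T-\mu S,\qquad\text{where}\quad\mu=\frac{|\rho|}{2H},\quad\gamma=a\mu=\frac{1-J}2. \label{link}
\end{equation}

\smallskip
\textit{Step 4. Bounds for the coefficients}

First,
\begin{equation}
\mu^2=\frac\varphi{2H^2}\le\frac23. \label{mu}
\end{equation}
Indeed $\sum\lambda_i^2=2H-1$, so $|s_3|\le(2H/3)^{3/2}\le H^2/3+H/4$. As $H\ge2/3$, we get $\varphi=(H-1)^2-s_3\le4H^2/3$.

Next, $\delta=(s_2^2-3s_3)/(s_2^2-s_3)$, and one of the following holds.

(i) $s_3\le0$. Then $\delta\ge1$.

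(ii) $\lambda_1,\lambda_2,\lambda_3$ are positive. Then $\delta\ge J/3$, because
\[
H\varphi\,(3\delta-J)=2(s_2^2+3s_2s_3-4s_3)=2\sum\lambda_i^3(\lambda_j-\lambda_l)^2\ge0,
\]
where again $\{i,j,l\}=\{1,2,3\}$.

(iii) Two of $\lambda_1,\lambda_2,\lambda_3$ are negative. Then $J>1$ and $\delta\ge J/4$. To prove this, let $-2\ell$ be the sum of the two negative numbers. Their product is at most $\ell^2$, so
\[
e:=-s_2\ge2\ell+3\ell^2,\qquad s_3\le(1+2\ell)\ell^2 .
\]
In particular $J>1$. We have $H\varphi\,(4\delta-J)=e^2(3+e)-s_3(11+9e)$, and $e^2(3+e)/(11+9e)$ increases with $e$. So it is enough to observe that
\[
(2+3\ell)^2(3+2\ell+3\ell^2)-(1+2\ell)(11+18\ell+27\ell^2)=1+4\ell+27\ell^4>0 .
\]

In all three situations $\delta\ge J/4$, and $\delta\ge1/4$ whenever $J\ge3/4$.

\smallskip
\textit{Step 5. Positivity of $Q$}

We show that
\begin{equation}
Q\ge c\,(T^2+Z^2). \label{Qpos}
\end{equation}
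This will finish the proof. Indeed, (\ref{SN}), (\ref{link}), and (\ref{mu}) give $d^2\le4N^2+C(T^2+Z^2)$. The terms of $Q$ containing $d$ add up to at least $-T^2/2-3d^2/2$, so $Q\ge9N^2-C(T^2+Z^2)$. Hence (\ref{Qpos}) implies that $Q$ controls $T^2+Z^2+N^2$, and therefore $v^2+h^2$.

\smallskip
Case 1: $3/2\le J<3$. Here $-1\le\gamma\le0$, and the coefficient of $d^2$ in $Q$ is at least $-1$. By (\ref{link}),
\[
-Td-d^2=(|\gamma|-\gamma^2)T^2+(1+2\gamma)\mu TS-\mu^2S^2\ge-\frac54T^2-\frac65\mu^2S^2 .
\]
With $X=16-36/(4J+15)$, we obtain
\[
Q\ge\Big(J+\frac{15}4\Big)\Big(T+\frac{12Z}{4J+15}\Big)^2+XZ^2+30N^2-\Big(5+\frac65\mu^2\Big)S^2 .
\]
By (\ref{SN}) and the Cauchy--Schwarz inequality,
\[
S^2\le\Big(\frac{a^2}X+\frac\delta{30}\Big)(XZ^2+30N^2).
\]
So (\ref{Qpos}) follows if $\Theta=(5+6\mu^2/5)(a^2/X+\delta/30)$ is at most a universal constant less than $1$. By (\ref{link}) and (\ref{mu}),
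\[
\Theta\le\frac{15-5\delta+\frac3{10}(J-1)^2}X+\frac{29}{150}\delta .
\]
The right side decreases in $\delta$ because $X<16$, so we may replace $\delta$ by $J/4$. It remains to check that
\[
15-\frac54J+\frac3{10}(J-1)^2<\Big(16-\frac{36}{4J+15}\Big)\Big(1-\frac{29J}{600}\Big)\qquad\text{on }\Big[\frac32,3\Big].
\]
On this interval the left side is convex and the right side is concave. At the endpoints the inequality reads exactly $13.2<13.25$ and $12.45<12.54$.

\smallskip
Case 2: $J\le3/2$, and either $J\ge3/4$ or $\delta\ge1/3$. We use $-Td\ge-JT^2/3-3d^2/(4J)$. The remaining coefficient of $d^2$ is $15/(4J)-5/2\ge0$. By (\ref{Plow}),
\[
Q\ge\Big(5+\frac23J\Big)T^2+6TZ+(1+15\omega)Z^2 .
\]
If $J\ge3/4$, then $\omega\ge1/23$, and the product of the diagonal coefficients is at least $209/23>9$. If $\delta\ge1/3$, then $\omega\ge1/17$, and the product is at least $160/17>9$. In both cases (\ref{Qpos}) holds.

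\smallskip
Case 3: $J<3/4$ and $\delta<1/3$. Only situation (ii) is possible, so $15\omega\ge5J/6$. Also $a^2>8/3$ and $\omega<1/17$. Put $m=S/a$, so that $d=\gamma(T-m)$. From (\ref{Plow}),
\[
5P\ge\frac56JZ^2+200\big(m-(1+\omega)Z\big)^2 .
\]
Now use $-Td\ge-JT^2/4-d^2/J$. The remaining coefficient of $d^2$ is at least $13/6$. With $\beta=(1-J)^2/2$, we have
\[
\frac{13}6\gamma^2(T-m)^2+200\big(m-(1+\omega)Z\big)^2\ge\beta\big(T-(1+\omega)Z\big)^2 .
\]
Therefore
\[
Q\ge\Big(5+\frac34J\Big)T^2+6TZ+\Big(1+\frac56J\Big)Z^2+\beta\big(T-(1+\omega)Z\big)^2 .
\]
If $TZ\ge0$, then (\ref{Qpos}) is clear. If $TZ<0$, the last term is at least $\beta(T-Z)^2$, and the resulting form has determinant
\[
\Big(5+\frac34J+\beta\Big)\Big(1+\frac56J+\beta\Big)-(3-\beta)^2\ge2-\frac{85}{12}J+\frac{53}8J^2>\frac1{10}.
\]
This proves (\ref{Qpos}), and with it (\ref{goal}).
\end{proof}

\subsection{Growth of total curvatures on a graph}

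On the graph $\Sigma$ of $u$ we take the upward normal, and put $f=\nu_{n+1}>0$ and $z=x_{n+1}|_\Sigma$. Then
\begin{equation}
\nabla^2z=fA,\qquad\nabla f=-A\nabla z,\qquad f\,d\Sigma=dx. \label{graph}
\end{equation}
The next estimate extends the classical area bound for minimal graphs and uses the same truncation of the height. It involves no bound for $u$ or $Du$.

\begin{proposition}\label{PG}
Let $u\in C^2(\mathbb R^n)$, and suppose that its graph $\Sigma$ satisfies $\lambda\in\overline\Gamma_k$. Then for every ball $\mathbf B_R\subset\mathbb R^{n+1}$ of radius $R$,
\[
\int_{\Sigma\cap\mathbf B_R}\sigma_j\,d\Sigma\le C(n)R^{n-j},\qquad 0\le j\le k-1 .
\]
\end{proposition}

\begin{proof}
Let $\Phi$ be a smooth function on $\mathbb R^{n+1}$ that vanishes when $|(x_1,\dots,x_n)|$ is large. For any $C^2$ graph, we claim that
\begin{multline}
\int_\Sigma\sigma_j\,\partial_{n+1}\Phi\,d\Sigma\\
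=\int_{\mathbb R^n}\left[(j+1)\sigma_j\partial_\nu\Phi+\tr\left(T_{j-1}D^2\Phi|_{T\Sigma}\right)-(j+1)\sigma_{j+1}\Phi\right]dx. \label{id}
\end{multline}
By approximation, we may assume that $u$ is smooth. From (\ref{graph}),
\begin{align*}
\dv(T_j\nabla z)&=(j+1)\sigma_{j+1}f,\\
T_j\nabla z&=\sigma_j\nabla z+T_{j-1}\nabla f,\\
\langle\nabla z,\nabla\Phi\rangle&=\partial_{n+1}\Phi-f\partial_\nu\Phi .
\end{align*}
Two integrations by parts give
\[
-(j+1)\int_\Sigma\sigma_{j+1}f\Phi=\int_\Sigma\sigma_j(\partial_{n+1}\Phi-f\partial_\nu\Phi)-\int_\Sigma f\dv(T_{j-1}\nabla\Phi).
\]
Since $\dv(T_{j-1}\nabla\Phi)=\tr(T_{j-1}D^2\Phi|_{T\Sigma})+j\sigma_j\partial_\nu\Phi$, this is (\ref{id}).

Center the ball at the origin. Let $\eta(x)\ge0$ equal $1$ for $|x|\le R$ and $0$ for $|x|\ge2R$, with $|D^i\eta|\le CR^{-i}$ for $i\le2$. Put $I_j(R)=\int_{|x|<R}\sigma_j\,dx$ and $I_{-1}=0$. For $j\le k-1$, identity (\ref{id}) with $\Phi=\eta$ gives
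\[
I_{j+1}(R)\le CR^{-1}I_j(2R)+CR^{-2}I_{j-1}(2R).
\]
By induction, $I_j(R)\le CR^{n-j}$ for all $j\le k$ and all $R$.

Now take $\Phi=\eta(x)\,Rg(x_{n+1}/R)$, where $g$ is a fixed smooth nondecreasing function whose derivative has compact support and equals $1$ on $[-1,1]$. The left side of (\ref{id}) is at least $\int_{\Sigma\cap\mathbf B_R}\sigma_j$. The right side is at most
\[
C\left[I_j(2R)+R^{-1}I_{j-1}(2R)+RI_{j+1}(2R)\right]\le CR^{n-j}.\qedhere
\]
\end{proof}

In Theorem \ref{T1}, the mean curvature is allowed to change sign. We deal with this by flattening the graph outside one nodal domain. Sard's theorem was used at flat points in a similar way by Sacksteder [S].

\begin{proposition}\label{PS}
Let the graph $\Sigma$ of $u\in C^\infty(\mathbb R^n)$ solve (\ref{eq}), and let $\mathcal O$ be a component of $\{H>0\}$. Then
\[
\int_{\mathcal O\cap\mathbf B_R}H\,d\Sigma\le C(n)R^{n-1}.
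\]
\end{proposition}

\begin{proof}
Identify $\mathcal O$ with its projection to $\mathbb R^n$. On $\partial\mathcal O$ we have $|A|=|H|=0$, that is, $D^2u=0$. So the one-forms $\alpha_i=\mathbf 1_{\mathcal O}\,du_i$ are continuous. We show that they are closed in the sense of distributions.

Fix a ball $B$. By Sard's theorem, the compact set $G=u_i(\partial\mathcal O\cap\overline B)$ has measure zero. Choose smooth functions $0\le g_m\le1$ that vanish near $G$ and tend to $1$ pointwise off $G$. The forms $\mathbf 1_{\mathcal O}\,g_m(u_i)\,du_i$ vanish near $\partial\mathcal O\cap B$, so they are smooth and closed in $B$. They converge boundedly almost everywhere to $\alpha_i$, because $du_i=0$ almost everywhere on $u_i^{-1}(G)$. Hence $\alpha_i$ is closed.

It follows that $\mathbf 1_{\mathcal O}D^2u=D^2\tilde u$ for some $\tilde u\in C^2(\mathbb R^n)$. As $\mathcal O$ is connected, we may add an affine function so that $\tilde u=u$ on $\mathcal O$. The graph of $\tilde u$ satisfies $\lambda\in\overline\Gamma_2$, and Proposition \ref{PG} applies with $j=1$.
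\end{proof}

\section{Integral curvature estimate and rigidity}

An open part $\mathcal O$ of a solution of (\ref{eq}), with $H\ge0$ on $\mathcal O$, is called \emph{stable} if
\begin{equation}
\int V\eta^2\le\int|\nabla_F\eta|^2 \label{stab}
\end{equation}
for all Lipschitz functions $\eta$ with compact support in $\mathcal O$. This says that the second variation of $\int H$ is nonnegative [R], [ACE].

Graphs are stable by the usual argument. If $\sigma_k\equiv0$, then (\ref{graph}) and the Codazzi equation give
\[
\dv(T_{k-1}\nabla f)=-\langle\nabla\sigma_k,\nabla z\rangle-\tr(T_{k-1}A^2)f=-\tr(T_{k-1}A^2)f .
\]
Multiply by $\eta^2/f$ and integrate by parts. If $T_{k-1}\ge0$ on the support of $\eta$, we get
\begin{equation}
\int\tr(T_{k-1}A^2)\,\eta^2\le\int\langle T_{k-1}\nabla\eta,\nabla\eta\rangle. \label{stabk}
\end{equation}
For $k=2$ this is (\ref{stab}).

\begin{proposition}\label{PI}
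Let $\Sigma^n$ be a smooth solution of (\ref{eq}) with $n=3$ or $4$, and let $\mathcal O$ be a stable component of $\{H>0\}$. Then
\begin{equation}
\int_{\mathcal O}HK^3\zeta^3\le C\int_{\mathcal O}H|\nabla\zeta|^3 \label{L3}
\end{equation}
for every Lipschitz function $\zeta\ge0$ with compact support in $\Sigma$. The constant $C$ is universal.
\end{proposition}

\begin{proof}
All integrals are over $\mathcal O_+=\mathcal O\cap\{V>0\}$. Write
\[
\mathcal D=|\nabla_F\ln V|^2+|\nabla_F\ln H|^2 .
\]

\textit{Step 1. Test functions supported in $\mathcal O_+$}

Let $\eta$ be Lipschitz with compact support in $\mathcal O_+$. Since $|\nabla_F\ln K|^2\le\mathcal D/2$, there is a universal $\theta\in(0,1)$ such that
\[
\theta\Big(\frac14|\nabla_F\ln K|^2+\varepsilon\mathcal D\Big)\ge\frac14|\nabla_F\ln K|^2+\frac\varepsilon2\mathcal D .
\]
Multiplying (\ref{Jac}) by $\theta K\eta^2$ and integrating,
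\[
\int K\eta^2\Big(\frac14|\nabla_F\ln K|^2+\frac\varepsilon2\mathcal D\Big)\le\theta\int KV\eta^2-2\theta\int K\eta\langle\nabla b,\nabla\eta\rangle_F .
\]
Stability, applied to $\sqrt K\,\eta$, gives
\[
\int KV\eta^2\le\int K\Big(\frac14\eta^2|\nabla_F\ln K|^2+\eta\langle\nabla\ln K,\nabla\eta\rangle_F+|\nabla_F\eta|^2\Big).
\]
Add the two inequalities. The terms $|\nabla_F\ln K|^2$ cancel, and the cross terms are absorbed by the term in $\mathcal D$. We obtain
\begin{equation}
\int KV\eta^2\le C\int K|\nabla_F\eta|^2. \label{Cacc}
\end{equation}

\textit{Step 2. Passing across the degenerate set}

We first show that
\begin{equation}
\int K\zeta^2|\nabla_F\ln V|^2<\infty. \label{fin}
\end{equation}
For $s>0$, let $\chi_s=\min\{1,(V/s-1)_+\}$. Since $V=0$ on $\partial\mathcal O$, the restriction of $\zeta\chi_s$ to $\mathcal O$ has compact support in $\mathcal O_+$. Multiply (\ref{Jac2}) by $K\zeta^2\chi_s$ and integrate by parts, using $2\nabla K=K(\nabla\ln V-\nabla\ln H)$. The term containing $\nabla\chi_s$ has a favorable sign, so
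\begin{multline*}
\frac16\int K\zeta^2\chi_s|\nabla_F\ln V|^2\\
\le\int K\chi_s\Big(3V\zeta^2+\frac12\zeta^2\langle\nabla\ln V,\nabla\ln H\rangle_F-2\zeta\langle\nabla\ln V,\nabla\zeta\rangle_F\Big).
\end{multline*}
By (\ref{VK}), $K|\nabla_F\ln H|^2\le3|\nabla H|^2$, which is bounded on the support of $\zeta$. Young's inequality therefore bounds the left side independently of $s$. Letting $s\to0$ gives (\ref{fin}).

Now put $\eta=\zeta\chi_s$ in (\ref{Cacc}). By (\ref{fin}),
\[
\int K\zeta^2|\nabla_F\chi_s|^2\le4\int_{\{s<V<2s\}}K\zeta^2|\nabla_F\ln V|^2\longrightarrow0\qquad\text{as }s\to0 .
\]
So (\ref{Cacc}) holds with $\zeta$ in place of $\eta$.

\smallskip
\textit{Step 3. H\"older's inequality}

Apply the last conclusion to $\zeta^{3/2}$. As $V=HK^2$ and $F\le2HI$,
\[
\int HK^3\zeta^3\le C\int HK\zeta|\nabla\zeta|^2\le C\Big(\int HK^3\zeta^3\Big)^{1/3}\Big(\int H|\nabla\zeta|^3\Big)^{2/3}.
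\]
This gives (\ref{L3}).
\end{proof}

In the remaining proofs, $r$ is the geodesic distance from a fixed point of $\Sigma$, and
\[
\zeta_R=\min\Big\{1,\Big(2-\frac{\ln r}{\ln R}\Big)_+\Big\}.
\]
If $g\ge0$ and $\int_{B_R}g=O(R^m)$ for some $m>1$, then summing over dyadic annuli gives
\begin{equation}
\int g|\nabla\zeta_R|^m\le C(\ln R)^{1-m}\longrightarrow0\qquad\text{as }R\to\infty. \label{log}
\end{equation}
We also use the theorem of Hartman and Nirenberg [HN]: a complete flat hypersurface of $\mathbb R^{n+1}$ is a cylinder over a plane curve.

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\mathcal O$ be a component of $\{H\ne0\}$. In Theorem \ref{T2}, the hypotheses say that $H>0$ on $\mathcal O$, that $\mathcal O$ is stable, and that $\int_{\mathcal O\cap B_R}H=O(R^3)$.

The same three facts hold in Theorem \ref{T1}. After replacing $u$ by $-u$ if necessary, $H>0$ on $\mathcal O$. Stability is (\ref{stabk}). The growth bound follows from Proposition \ref{PS}, because $n-1\le3$ and a geodesic ball lies in a Euclidean ball of the same radius.

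By Proposition \ref{PI} and (\ref{log}) with $m=3$, we have $K=0$ on $\mathcal O$. So $A$ has rank one on each such component, while $A=0$ where $H=0$. By the Gauss equation, $\Sigma$ is flat. Being complete, it is a cylinder over a plane curve.

If $\Sigma$ is a graph, its parallel $(n-1)$-dimensional rulings are not vertical. Thus $u$ has constant derivatives in $n-1$ independent directions, which is the form stated in Theorem \ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $0\le T_{n-2}\le2\sigma_{n-2}I$ and $\tr(T_{n-2}A^2)=-n\sigma_n\ge0$. Proposition \ref{PG} gives $\int_{B_R}\sigma_{n-2}=O(R^2)$. By (\ref{stabk}) with $k=n-1$ and (\ref{log}) with $m=2$, we get $\sigma_n\equiv0$.

Now all the $\sigma_j(\lambda)$ are nonnegative, so all the $\lambda_i$ are nonnegative. Since $\sigma_{n-1}=0$, at most $n-2$ of them are positive. Hence $u$ is convex and $D^2u$ has rank at most $n-2$.

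The gradient image of a differentiable convex function on $\mathbb R^n$ has nonempty interior in its affine hull. By Sard's theorem, that hull has dimension at most $n-2$. So $u$ has constant derivatives in two independent directions, as claimed.
\end{proof}

\end{document}
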